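\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{array}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{bourgain}{Bourgain's Double Recurrence Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ml}{Martin-L\"of}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\tA}{\widetilde A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Upcrossings and Commuting Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double ergodic averages of two commuting
measure-preserving actions of a countable amenable group converge almost
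everywhere, with a bound on upcrossings that does not depend on the system.
The averages may be taken along all cubes in $\mathbb Z^m$, along all balls
in a group of polynomial growth, and in general along a fixed subsequence of
any two-sided F{\o}lner sequence. We further show that the points at which
all computable double averages for commuting transformations converge are
exactly the \ml\ random points.
\end{abstract}

\maketitle

\section{Introduction}

A bounded sequence diverges exactly when it crosses some interval infinitely
often. A bound on upcrossings therefore proves an ergodic theorem, and an
effective bound also identifies points at which the theorem holds. Both steps
are well understood for Birkhoff's averages. We carry them out for the
averages associated with two commuting transformations, where almost
everywhere convergence is itself a long-standing problem. We first describe
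that problem and then turn to randomness.

\subsection{Double ergodic averages}

Let $T$ and $S$ be commuting measure-preserving transformations of a
probability space $(X,\mu)$, and let $f$ and $h$ be bounded and measurable.
The problem (see \cite{fra,dkst}) is whether
\begin{equation}\label{double}
\frac1N\sum_{i<N}f(T^ix)\,h(S^ix)
\end{equation}
converges for almost every $x$. The classical result is the following.

\begin{bourgain}[\cite{bou}]
The averages \eqref{double} converge almost everywhere when $T$ and $S$ are
powers of a single transformation.
\end{bourgain}

Convergence in norm is due to Conze and Lesigne \cite{cl}, and Tao
\cite{tao} extended it to any number of commuting transformations. Durcik,
Kova\v c, \v Skreb, and Thiele \cite{dkst} bounded the number of fluctuations
of \eqref{double} in norm. Almost everywhere convergence has been proved for
distal systems \cite{ds}, for polynomial iterates of distinct degrees
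\cite{kmt,kos}, and, in a recent preprint, for any number of consecutive
powers of a mixing transformation \cite{oai}.

The same question makes sense for a countable amenable group $G$. Let
$(T_g)$ and $(S_g)$ be measure-preserving actions of $G$ which commute with
each other. For finite $F\subseteq G$, put
\[A_F(f,h)(x)=\frac1{|F|}\sum_{g\in F}f(T_gx)\,h(T_gS_gx).\]
When $G=\mathbb Z$, replacing $S$ by $T^{-1}S$ gives \eqref{double}. A
sequence $(F_j)$ is a \emph{two-sided F{\o}lner sequence} if
$|gF_j\triangle F_j|+|F_jg\triangle F_j|=o(|F_j|)$ for each $g$. Every
countable amenable group has one, and Bergelson, McCutcheon, and Zhang
\cite{bmz} proved norm convergence along such sequences (see also
\cite{zk}). The pointwise theorem for one action is due to Lindenstrauss
\cite{lin}.

\begin{definition}
For a real sequence $(c_j)$, let $J_\epsilon(c_j)$ be the supremum of the $K$
for which there are $j_1<j_1'\le j_2<j_2'\le\dots\le j_K<j_K'$ with
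$|c_{j_i}-c_{j_i'}|\ge\epsilon$ for all $i$. We call these pairs
\emph{jumps}.

A sequence $(F_j)$ of finite subsets of $G$ is \emph{uniformly good} if for
all $\epsilon,\gamma>0$ there is a $K$ such that
\[\mu\{x: J_\epsilon(A_{F_j}(f,h)(x))>K\}\le\gamma\]
for all commuting actions $T,S$ on any probability space and all measurable
$f,h:X\to[-1,1]$.
\end{definition}

Every upcrossing of an interval of length $\epsilon$ is a jump. Along a
uniformly good sequence, the averages of bounded functions converge almost
everywhere. Our main result is the following.

\begin{theorem}\label{main}
The following sequences are uniformly good:
\begin{enumerate}
\item the cubes $\{0,\dots,N-1\}^m$, $N\ge1$, in $\mathbb Z^m$;
\item the word-metric balls in a finitely generated group of polynomial
growth;
\item any increasing sequence of finite subgroups with union $G$;
\item some subsequence of any given two-sided F{\o}lner sequence in any
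countably infinite amenable group.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{two}
If $T$ and $S$ are commuting measure-preserving transformations,
$1<p<\infty$, $f\in L^p$, and $h\in L^{p/(p-1)}$, then \eqref{double}
converges almost everywhere.
\end{corollary}

The case $G=\mathbb Z$ is closely tied to the triangular Hilbert transform
\cite{dkst}, and we have not been able to determine whether the most recent
work on that operator already yields it. Our proof uses no Fourier analysis
and no commutativity in $G$. We know of no earlier pointwise theorem for
these averages in arbitrary systems over general amenable groups.

\subsection{Algorithmic randomness}

A point of the Cantor space $2^\omega$ is \emph{\ml\ random} if it avoids
$\bigcap_iV_i$ whenever the $V_i$ are uniformly effectively open and have
Lebesgue measure at most $2^{-i}$. V'yugin \cite{vy} used Bishop's upcrossing
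inequality to show that computable Birkhoff averages converge at such points.
Franklin and Towsner \cite{ft} proved the converse by building a
transformation that forces upcrossings. We obtain the same characterization
for double averages.

\begin{theorem}\label{random}
A point $x\in2^\omega$ is \ml\ random if and only if the averages
\eqref{double} are defined and converge at $x$ for all commuting computable
measure-preserving $T,S$ and all computable $f,h:2^\omega\to\mathbb R$.
\end{theorem}

Table \ref{summary} places these results beside those for single averages.

\begin{table}[ht]
\setlength{\extrarowheight}{1.5pt}
\begin{tabular}{c|c|c}
Convergence & One action & Two commuting actions\\
\hline
In norm & mean ergodic theorem & \cite{cl,bmz}\\
Almost everywhere & Birkhoff, \cite{lin} & Theorem \ref{main}\\
At random points & \cite{vy,ft} & Theorem \ref{random}
\end{tabular}
\smallskip
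\caption{Single and double averages}\label{summary}
\end{table}

The plan of the proof has a parallel in \cite[Section 5]{ft}. There the upcrossings
of a function are controlled by those of an approximation, after removing a
small set on which the error has large averages. The error in \cite{ft} is
small in $L^1$. Ours need not be small in any $L^p$, and the main work is to
show that it can still be confined to a small set, at all scales at once.

Three ideas are borrowed. We build approximations by the energy
argument of weak regularity \cite{fk}, truncating as in \cite{ttv}. Tao
\cite{tao2} applied regularity across many scales to multilinear Hilbert
transforms. The strategy of beating a logarithmic loss in complexity by a
power gain in uniformity goes back to Bourgain \cite{bou}.

Section \ref{notation} sets up a combinatorial model of an orbit, and Section
\ref{pieces} constructs the approximations. Section \ref{estimate} contains
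the main estimate. We deduce the ergodic theorems in Section \ref{upcross}
and discuss random points in Section \ref{discussion}.

\section{Notation and Diagrams}\label{notation}

We represent $T_zS_wx$ by the point $(z,w)$ of $\Omega=G\times G$, and call
$z$ its \emph{height} and $w$ its \emph{position}. There are two kinds of
\emph{lines}: the \emph{verticals} $\{(z,c):z\in G\}$ and the
\emph{diagonals} $\{(z,zc):z\in G\}$. Each point lies on one line of each
kind. A line $\ell$ has one point at each height $z$, whose position we
denote by $p_\ell(z)$. Thus
\begin{equation}\label{move}
p_\ell(z')\in\{e,z'z^{-1}\}\,p_\ell(z).
\end{equation}
If lines $\ell$ and $\ell'$ of different kinds cross at height $z_0$, then
\begin{equation}\label{cross}
p_\ell(gz_0)=g^*p_{\ell'}(gz_0),
\end{equation}
where $g^*=g^{-1}$ if $\ell$ is vertical and $g^*=g$ if $\ell$ is diagonal.
We put $E^*=\{g^*:g\in E\}$.

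For a function $\varphi$ on $\Omega$, let
$\varphi_\ell(z)=\varphi(z,p_\ell(z))$. For finite $P\subseteq G$, let
$\ip uv_P=|P|^{-1}\sum_{z\in P}u(z)v(z)$.

Partitions $\cR_0,\cR_1,\dots$ of $G$ into finite \emph{tiles} are
\emph{nested} if each refines the next. We write $R_k(g)$ for the tile of
$\cR_k$ containing $g$, and use $P_k(g)$ and $Q_k(g)$ similarly. A tile
always carries its \emph{level} $k$. It is \emph{maximal} in a collection if
no tile of higher level in the collection contains it.

\begin{definition}
Let $0<\delta\le1/2$. Nonempty finite sets $F_0,\dots,F_L\subseteq G$ are
\emph{$\delta$-separated} if there are nested partitions $(\cP_j)$, nested
partitions $(\cQ_j)$, and finite symmetric sets $B_j\subseteq C_j$, for
$j\le L+1$, with the following properties. Here $E_j=C_jF_jC_j$ and
$D_j=(\{e\}\cup E_j\cup E_j^{-1})^2$ for $j\le L$.
\begin{itemize}
\item[(S1)] If $P\in\cP_j$ and $Q\in\cQ_j$, then $PP^{-1}\subseteq B_j$,
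$QQ^{-1}\subseteq C_j$, and $|B_j^2Q|\le2|Q|$.
\item[(S2)] $|C_jE_jC_j|\le(1+\delta)|F_j|$.
\item[(S3)] In each tile $R$ of $\cP_{j+1}$ or $\cQ_{j+1}$, at least
$\frac78|R|$ elements $g$ satisfy $D_jg\subseteq R$.
\end{itemize}
A point $(z,w)$ is \emph{$j$-deep} if $D_jz\subseteq P_{j+1}(z)$ and
$D_jw\subseteq Q_{j+1}(w)$. We write $I(\omega)$ for the set of $j\le L$ such
that $\omega$ is $j$-deep.
\end{definition}

Informally, $F_j$ is much larger than the tiles of level $j$ and much smaller
than those of level $j+1$. The $\cP_j$ divide heights and the $\cQ_j$ divide
positions. A useful example is an increasing sequence of finite subgroups
$F_j=B_j=C_j$, with both partitions given by right cosets. In that example
every point is deep.

Until the end of Section \ref{estimate}, we fix a $\delta$-separated sequence
and functions $f,h:\Omega\to[-1,1]$, each supported on at most $N$ points.
We always read $f$, and functions derived from it, along verticals. We read
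$h$, and functions derived from it, along diagonals. Constants in $O(\cdot)$
are absolute; in particular they do not depend on $L$.

Suppose $\varphi$ and $\psi$ are read along different kinds of lines. Let
$\ell$ and $\ell'$ be the corresponding lines through $\omega=(z_0,w_0)$, and
define
\begin{align*}
A_j(\varphi,\psi)(\omega)&=\frac1{|F_j|}\sum_{g\in F_j}
\varphi_\ell(gz_0)\psi_{\ell'}(gz_0),\\
\tA_j(\varphi,\psi)(\omega)&=\frac1{|F_j|}\sum_{g\in F_j}
\ip{\varphi_\ell}{\psi_{\ell'}}_{P_j(gz_0)}.
\end{align*}
Figure \ref{picture} shows one term of the second sum.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.85]
\fill[gray!20] (-1.2,1.9) rectangle (4,2.4);
\draw (0,-0.3)--(0,3.2) node[above] {$\ell$};
\draw (-0.3,-0.3)--(3.2,3.2) node[above] {$\ell'$};
\draw[line width=2pt] (0,1.9)--(0,2.4);
\draw[line width=2pt] (1.9,1.9)--(2.4,2.4);
\fill (0,0) circle (2pt);
\node[left] at (-0.1,0.1) {$\omega$};
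\node[right] at (4,2.15) {$P_j(gz_0)$};
\draw[<->] (-1.6,0)--(-1.6,3) node[midway,left] {$F_jz_0$};
\end{tikzpicture}
\caption{Two lines compared on a tile of heights}\label{picture}
\end{figure}

Let $V\subseteq B_jF_jz_0$ be the union of the tiles of $\cP_j$ meeting
$F_jz_0$. Both averages use probability weights on $V$ bounded by $1/|F_j|$,
and $|V|\le(1+\delta)|F_j|$. Hence
\begin{equation}\label{discrete}
|A_j(f,h)-\tA_j(f,h)|\le2\delta.
\end{equation}

\section{Pieces of the Construction}\label{pieces}

We begin with two variants of Doob's upcrossing argument. Time runs from high
levels to low levels.

\begin{lemma}[Densities]\label{densities}
Let $\cR_0,\dots,\cR_m$ be nested, let $Y_0\subseteq\dots\subseteq Y_m$ be
finite subsets of $G$, and let $\theta>0$. Put
$\pi_k(g)=|Y_k\cap R_k(g)|/|R_k(g)|$.
\begin{itemize}
\item[(a)] Let $\mathcal C$ be a collection of tiles such that
$\pi_k\le\theta$ on each $R\in\mathcal C$ of level $k$. The union of the
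corresponding sets $Y_k\cap R$ has size at most $\theta|\bigcup\mathcal C|$.
\item[(b)] Call $R\in\cR_k$ a \emph{$\theta$-drop} if, on $R$, we have
$\pi_k<\theta/2$ and there is a $j>k$ with $\pi_j\ge\theta$ and
$\pi_i\ge\theta/2$ for $k<i\le j$. The sizes of the $\theta$-drops sum to at
most $2|Y_m|/\theta$.
\item[(c)] Let $Y_k^+$ be the set of $g\in Y_{k+1}$ with
$\pi_{k+1}(g)<\theta$ and $|Y_{k+1}\cap R_k(g)|>2\theta|R_k(g)|$. Then
$\sum_{k<m}|Y_k^+|\le2|Y_m|$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), sum over the maximal tiles of $\mathcal C$.

For (b), note that $\pi_m,\dots,\pi_0$ is a nonnegative supermartingale on
each tile of $\cR_m$. By the maximal inequality it reaches $\theta$ at no
more than $|Y_m|/\theta$ points. After a drop it returns to $\theta$ on at
most half of the tile, and such a return must precede another drop. The total
is therefore at most $(1+\frac12+\frac14+\cdots)|Y_m|/\theta$.

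For (c), let $\pi'$ be the density of $Y_{k+1}$ in the tiles of level $k$. On
a tile $R$ of level $k+1$, concavity gives
\[\sum_R\min(\pi_k,\theta)\le\sum_R\min(\pi',\theta)
\le\sum_R\min(\pi_{k+1},\theta).\]
If $\pi_{k+1}<\theta$ on $R$, the gap in the second inequality is
$\sum_R(\pi'-\theta)^+\ge|Y_k^+\cap R|/2$. Now sum over $R$ and $k$, and use
$\sum_G\pi_m=|Y_m|$.
\end{proof}

\begin{lemma}[Resets]\label{resets}
Let $R$ be a tile of level $m$, let $H_0,\dots,H_m:R\to[-4,4]$, and let
$X_k(g)$ be the average of $H_k$ on $R_k(g)$. Call a tile of level $k<m$ a
\emph{reset} if $H_k$ and $H_{k+1}$ differ somewhere on it, and let $s(g)$
count the resets containing $g$. Then for $0<\epsilon\le1$,
\[\sum_{g\in R}J_\epsilon(X_k(g))\le65\epsilon^{-2}\sum_{g\in R}(1+s(g)).\]
\end{lemma}

\begin{proof}
Stop at level $m$. After a stop at level $t>0$, stop at the first $k<t$ at
which the tile is a reset, or $|X_k-X_t|\ge\epsilon/2$, or $k=0$. Call a stop
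a \emph{move} if the second condition holds and the first does not.

Let $X'$ be the average of $H_t$ on the new stopping tile, so $X'=X_k$ unless
that tile is a reset. Orthogonality gives
$\sum((X')^2-X_t^2)=\sum(X'-X_t)^2$ over the old stopping tile. If $M(g)$
counts the moves at $g$, then summing over all stops gives
\[\frac{\epsilon^2}4\sum_RM\le16|R|+16\sum_Rs.\]
A jump between levels $i<i'$ requires a move or a reset at a level in
$[i,i')$, so $J_\epsilon\le M+s$.
\end{proof}

We now construct the approximations. The parameter $n\ge2$ is always a power
of $2$. Everything in the rest of this section is stated for $f$ and applies
equally to $h$, with the two kinds of lines exchanged.

\begin{definition}
The \emph{$n$-run} of $f$ starts with $u=0$ on $\Omega$ and treats the levels
$k=L,\dots,0$ in turn. At level $k$ it repeats the following step for as long
as possible. Choose $P\in\cP_k$, $z\in P$, $Q\in\cQ_k$, and $v:P\to[-1,1]$
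such that at least $2^{-n}|Q|$ verticals $\ell$ satisfy
\[p_\ell(z)\in Q\quad\text{and}\quad\ip{(f-u)_\ell}v_P>1/n.\]
On each of these lines, replace $u_\ell$ on $P$ by $u_\ell+v/n$, truncated to
$[-1,1]$.

Each such step is an \emph{update} of level $k$. It \emph{affects} the points
of these lines with heights in $P$, and its \emph{hull} is
$P\times B_k^2Q$. We write $u^k_n(f)$ for $u$ at the end of level $k$, and
$r^k_n(f)=f-u^k_n(f)$.
\end{definition}

\begin{lemma}[Runs]\label{runs}
The $n$-run terminates, and $\sum_\Omega|r_n^k|^2\le N$ for all $k$. The
numbers of points affected by its updates sum to at most $n^2N$.

Moreover, let $\varphi$ be $r_n^k$, $r_{2n}^k$, or $r_n^k-r_{2n}^k$. Then
$|\varphi|\le2$, and for every $z\in G$, $Q\in\cQ_k$, and $v:G\to[-2,2]$,
\begin{equation}\label{sparse}
\#\{\ell: p_\ell(z)\in Q,\ |\ip{\varphi_\ell}v_{P_k(z)}|>4/n\}
\le4\cdot2^{-n}|Q|.
\end{equation}
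\end{lemma}

\begin{proof}
Truncation does not increase the distance to $f$. So an update lowers
$\sum|f-u|^2$ by at least $(2/n^2-1/n^2)|P|$ on each line it changes. This sum
starts at no more than $N$, which proves the first assertions. The bound on
$\varphi$ holds because $f$, $u_n^k$, and $u_{2n}^k$ are bounded by $1$.

At the end of level $k$, neither $v/2$ nor $-v/2$ permits an update. Hence at
most $2\cdot2^{-n}|Q|$ of the lines in question have
$|\ip{(r_n^k)_\ell}v_{P_k(z)}|>2/n$. The same is true of $r_{2n}^k$, and
\eqref{sparse} follows.
\end{proof}

From now on we consider the $n$-run and the $2n$-run of $f$ together. Let
$q(\omega)$ be the number of their updates which affect $\omega$. By Lemma
\ref{runs} and (S1),
\begin{equation}\label{budget}
\sum_\omega q(\omega)\le5n^2N,\qquad
\sum_{\text{updates }U}|\operatorname{hull}(U)|\le10n^24^nN.
\end{equation}

\begin{definition}
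The \emph{type of $\omega$ at level $k$} is the set of updates of level at
least $k$ which affect $\omega$. For a nonempty type $a$, let $k(a)$ be the
least level of its members, and let $\Omega_k^a$ be the set of points with
type $a$ at level $k$.
\end{definition}

We will use three immediate properties of types.
\begin{itemize}
\item Two points of a vertical with heights in the same tile of $\cP_k$ have
the same type at level $k$.
\item The values of $u_n^k$ and $u_{2n}^k$ at a point depend only on its
height and its type at level $k$. They vanish if the type is empty.
\item We have $\Omega_0^a\subseteq\dots\subseteq\Omega^a_{k(a)}$. Since
$\omega$ has at most $q(\omega)$ nonempty types,
\begin{equation}\label{typesum}
\sum_a|\Omega^a_{k(a)}|\le5n^2N.
\end{equation}
\end{itemize}

Call $\omega$ \emph{tame} if $q(\omega)\le n^3$ and $\omega$ lies in the hulls
of at most $8^n$ updates. By \eqref{budget}, all but $O(N/n)$ points are
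tame. Let $\ell'$ be a diagonal and let $a$ be a nonempty type. A
\emph{witness} for $(\ell',a)$ is a tile $P_k(z_0)$ such that the point of
$\ell'$ at height $z_0$ is tame and has type $a$ at level $k$. Let
$Z_{\ell',a}$ be the union of these witnesses.

\begin{lemma}[Few Types]\label{few}
For each $\ell'$ and $z$, there are at most $2^{4n^4}$ types $a$ with
$z\in Z_{\ell',a}$. Furthermore,
$\sum_{\ell',a}|Z_{\ell',a}|\le2^{4n^4}\cdot10n^24^nN$.
\end{lemma}

\begin{proof}
Let $P_k(z_0)$ be a witness for $(\ell',a)$, and let $U\in a$ have level $i$
and tiles $P,Q$. Then $P_k(z_0)\subseteq P$. Applying \eqref{move} to the
vertical which crosses $\ell'$ at height $z_0$ gives
$p_{\ell'}(z_0)\in B_iQ$. Applying it to $\ell'$ shows that the hull of $U$
contains every point of $\ell'$ with height in $P_k(z_0)$.

Among all witnesses on $\ell'$ which contain $z$, for all types, take one of
least level. Let $\omega$ be its tame point. The height of $\omega$ lies in
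every other such witness. So each $a$ with $z\in Z_{\ell',a}$ consists of at
most $n^3$ updates whose hulls contain $\omega$. There are at most
$(8^n+1)^{n^3}\le2^{4n^4}$ such sets. If there is any such $a$, then
$(z,p_{\ell'}(z))$ lies in a hull, so \eqref{budget} gives the second claim.
\end{proof}

\section{The Main Estimate}\label{estimate}

Fix $n$. Call one of $f,h$ the \emph{first} function and the other the
\emph{second}, and denote their lines by $\ell$ and $\ell'$ respectively.
Types and tameness refer to the first function. In the next two lemmas,
\begin{itemize}
\item $\varphi^k$ is $r_n^k-r_{2n}^k=u_{2n}^k-u_n^k$ for the first function;
\item $\psi^k$ is the remainder $r^k$ of one fixed run of the second
function, either the $n$-run or the $2n$-run.
\end{itemize}
For each nonempty type $a$ there is a function $\varphi_a:G\to[-2,2]$ with
$\varphi^k(z,w)=\varphi_a(z)$ for all $k$ and all $(z,w)\in\Omega_k^a$.

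We want $\tA_j(\varphi^j,\psi^j)$ to be small for all $j$ at once. For a
single $j$ this follows from \eqref{sparse}, but we cannot afford to sum over
$j$. Instead we use the fact that a correlation on a tile persists, at many
heights, through all lower levels. We follow it down until either the type
becomes scarce near $\ell'$ or the line $\ell'$ is updated. Both events happen
only a few times on average, and we apply \eqref{sparse} only at those times.

Let $a$ be a nonempty type, let $\omega'=(z,w)$ lie on $\ell'$, and put
$Y_k=\{y:(z,y)\in\Omega_k^a\}$. Define $W(a,\omega')$ to be the largest power
of two $\theta\in[2^{-7n^4},2]$ for which some $j<k(a)$ satisfies
\begin{gather}
|Y_{j+1}\cap E_j^*w\cap Q_{j+1}(w)|\ge\theta|F_j|,\label{near}\\
|\ip{\varphi_a}{\psi^j_{\ell'}}_{P_k(z)}|>4/n
\quad\text{for all }k\le j.\label{persist}
\end{gather}
If there is no such $\theta$, put $W(a,\omega')=0$.

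\begin{lemma}[Persistent Correlations]\label{weights}
$\sum_{a,\omega'}W(a,\omega')=O(n^62^{-n}N)$.
\end{lemma}

\begin{proof}
First fix $z$, $a$, and $\theta$. We apply Lemma \ref{densities} to the sets
$Y_k$, $k\le k(a)$, and the partitions $\cQ_k$. Write $\pi_k=\pi_k^a$ for the
densities and $Y=Y_{k(a)}$. Call $Q\in\cQ_j$ an \emph{exit} if
\begin{itemize}
\item[(i)] $Q$ is a $(\theta/8)$-drop, or
\item[(ii)] $\pi_j<\theta/8$ on $Q$ and some $w\in Q$ satisfies \eqref{near}.
\end{itemize}
We claim that the sizes of the exits sum to $O(|Y|/\theta)$.

Lemma \ref{densities}(b) handles (i). It also handles (ii) when
$\pi_{j+1}\ge\theta/4$ on $Q$, since then $Q$ is a $(\theta/4)$-drop. Consider
a remaining exit $Q$, with $w$ as in (ii), and let $Y_j^+$ be as in Lemma
\ref{densities}(c) with parameter $\theta/4$. The tiles of level $j$ which
meet $E_j^*w$ have total size at most $|C_jE_j^*|\le\frac32|F_j|$. Those in
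which $Y_{j+1}$ has density at most $\theta/2$ therefore contain at most
$\frac34\theta|F_j|$ of its points. By \eqref{near},
$|Y_j^+\cap E_j^*w|\ge\theta|F_j|/4$. It follows that
\[|Y_j^+\cap E_j^*C_jw'|\ge\theta|F_j|/4\quad\text{for every }w'\in Q.\]
Since $|E_j^*C_j|\le\frac32|F_j|$, double counting shows that at most
$6|Y_j^+|/\theta$ points $w'$ have this property. Lemma \ref{densities}(c)
now proves the claim.

Now suppose $W(a,\omega')=\theta>0$, with $\omega'=(z,w)$ and $j$ as in the
definition. Let $t\le j$ be least such that no update of the run defining
$\psi$, with level in $[t,j)$, affects $\omega'$. For $t\le k\le j$ we have
$\psi^k_{\ell'}=\psi^j_{\ell'}$ on $P_k(z)$, so
\begin{equation}\label{current}
|\ip{\varphi_a}{\psi^k_{\ell'}}_{P_k(z)}|>4/n\qquad(t\le k\le j).
\end{equation}
We divide the pairs $(a,\omega')$ into two classes.

In the first class, $Q_k(w)$ is an exit for some $k\in[t,j]$. Fix
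$z,a,\theta$ and an exit $Q$ of level $k$. By \eqref{sparse} for the second
function, with $v=\varphi_a$, at most $4\cdot2^{-n}|Q|$ positions $w\in Q$
satisfy \eqref{current} at level $k$. By the claim, $(z,a,\theta)$ contributes
$O(2^{-n}|Y|)$ to the sum. There are $O(n^4)$ values of $\theta$, so by
\eqref{typesum} this class contributes $O(n^62^{-n}N)$.

In the second class there is no such exit. Then $\pi_j(w)\ge\theta/8$ by
(ii), and hence $\pi_t(w)\ge\theta/16$ by (i). Fix $\omega'$ and $t$. The
number $\pi_t^a(w)$ is the proportion of the lines $\ell$ through
$\{z\}\times Q_t(w)$ whose point at height $z$ has type $a$ at level $t$. On
these lines $\varphi^t_\ell=\varphi_a$ on $P_t(z)$, and distinct types give
disjoint sets of lines. We apply \eqref{current} and \eqref{sparse}, now for
the first function with $v=\psi^t_{\ell'}$. The contribution of $(\omega',t)$,
summed over the relevant $a$, is at most
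\[16\sum_a\pi_t^a(w)\le64\cdot2^{-n}.\]

It remains to count the pairs $(\omega',t)$. If $t>0$, an update of level
$t-1$ affects $\omega'$, which allows at most $4n^2N$ pairs. If $t=0$, then
\eqref{current} shows that $|\psi^0_{\ell'}|^2$ has average greater than
$4/n^2$ on $P_0(z)$. Since $\sum|\psi^0|^2\le N$, this allows at most $n^2N$
points. So the second class contributes $O(n^22^{-n}N)$.
\end{proof}

\begin{lemma}[Confining the Error]\label{error}
All but $O(N/n)$ points $\omega$ satisfy
$|\tA_j(\varphi^j,\psi^j)(\omega)|\le12/n$ for every $j\in I(\omega)$.
\end{lemma}

\begin{proof}
It suffices to count the tame points at which the conclusion fails. Call them
\emph{centers}, and choose for each center $\omega=(z_0,w_0)$ a level
$j=j(\omega)\in I(\omega)$ at which it fails.

For a line $\ell'$ and a nonempty type $a$, let $V_k$ be the set of heights of
the points of $\ell'\cap\Omega_k^a$, and let $\sigma_k$ be its density in the
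tiles of $\cP_k$. Lemma \ref{densities} applies to these sets. A center
\emph{belongs to} $(\ell',a)$ if it lies on $\ell'$ and has type $a$ at level
$j+1$.

Put $\rho=2^{-6n^4}$. By Lemma \ref{densities}(a), at most
$\rho|Z_{\ell',a}|$ centers belonging to $(\ell',a)$ have
$\sigma_{j+1}(z_0)<\rho$. By Lemma \ref{few} there are $O(N/n)$ of these in
all, and we discard them.

A \emph{pair} is a remaining center $\omega$, on lines $\ell$ and $\ell'$,
together with a height $z\in F_jz_0$ such that
\[|\ip{\varphi^j_\ell}{\psi^j_{\ell'}}_{P_j(z)}|>8/n.\]
We give the pair level $j$ and mass $1/|F_j|$. The inner products are bounded
by $4$, so the pairs with a given center have total mass between $1/n$ and
$1$. It is therefore enough to show that all pairs together have mass
$O(N/n^2)$. We treat them in three groups.

\emph{Pairs at an update.} Suppose an update of level $j$ of the first
function affects the point of $\ell$ at height $z$. Fix this point and $j$.
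The pair is then determined by $\ell'$, and by \eqref{cross} the position
$p_{\ell'}(z)$ lies in a fixed right translate of $F_j$ or $F_j^{-1}$. The
tiles of $\cQ_j$ meeting this translate have total size at most $2|F_j|$. By
\eqref{sparse} these pairs have mass at most $8\cdot2^{-n}$. By
\eqref{budget}, the whole group has mass $O(n^22^{-n}N)$.

For any other pair, the point of $\ell$ at height $z$ has the same type $a$ at
levels $j$ and $j+1$. Since $\omega$ is $j$-deep, $a$ is also the type of
$\omega$ at level $j+1$. It is nonempty because the inner product is nonzero,
and $\varphi^j_\ell=\varphi_a$ on $P_j(z)$.

Fix $(\ell',a)$ and one of the $O(n^4)$ powers of two $\theta\in[\rho,1]$. We
consider only those remaining pairs whose centers belong to $(\ell',a)$ and
satisfy $\theta\le\sigma_{j+1}(z_0)<2\theta$. For $P\in\cP_j$, put
\[b(P)=|V_{j+1}\cap B_jF_j^{-1}P|\,/\,|F_j|.\]
The pairs of level $j$ at a given height $z$ have mass at most $b(P_j(z))$.

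\emph{Pairs with $b(P_j(z))<\theta/n^8$.} The tiles of level $j$ meeting
$F_j^{-1}z$ lie in $B_jF_j^{-1}z$, so
\[\sum_{y\in F_j^{-1}z}\sigma_j(y)\le b(P_j(z))|F_j|<\theta|F_j|/4.\]
Thus $\sigma_j<\theta/2$ on at least half of $F_j^{-1}z$. Deepness gives
$F_j^{-1}z\subseteq P_{j+1}(z_0)$, where $\sigma_{j+1}\ge\theta$. So at least
half of $F_j^{-1}z$ lies in $\theta$-drops of level $j$. By double counting
and Lemma \ref{densities}(b), there are at most $4|V_{k(a)}|/\theta$
possibilities for $(j,z)$. These pairs therefore have mass at most
$4|V_{k(a)}|/n^8$. Summing over $\theta$ and $(\ell',a)$ and using
\eqref{typesum}, we get $O(N/n^2)$.

\emph{Pairs with $b(P_j(z))\ge\theta/n^8$.} Let $P$, of level $i$, be maximal
among the tiles $P_j(z)$ of these pairs. Every such pair with $z\in P$ has
level at most $i$. Those of level $i$ have mass at most $b(P)|P|$. For one of
level $j<i$, we have $z_0\in V_{j+1}$ and
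$P_{j+1}(z_0)=P_{j+1}(z)\subseteq P$, and $\sigma_{j+1}<2\theta$ on this tile.
By Lemma \ref{densities}(a) there are at most $2\theta|P|$ such centers. Hence
the pairs with $z\in P$ have mass at most
\begin{equation}\label{mass}
3n^8b(P)|P|.
\end{equation}

We compare this with $W$. The function $\varphi_a\psi^i_{\ell'}$ is bounded by
$4$, and after a possible change of sign its average on $P$ exceeds $8/n$.
Stop the martingale of its averages on lower tiles when it first becomes at
most $4/n$. Optional stopping shows that at least $|P|/n$ heights $z'\in P$
are never stopped. At these heights \eqref{persist} holds with $j=i$.

Next we check \eqref{near} at $(z',w')$, where $z'\in P$ and
$w'=p_{\ell'}(z')$. Let $(z_0,w_0)$ be the $i$-deep center of a pair giving
rise to $P$. Then $P\subseteq B_iF_iz_0$, so both $P$ and $B_iF_i^{-1}P$ lie in
$D_iz_0\subseteq P_{i+1}(z_0)$. For each of the $b(P)|F_i|$ heights
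$y\in V_{i+1}\cap B_iF_i^{-1}P$, consider the line crossing $\ell'$ at height
$y$. Its point at height $z'$ also has type $a$ at level $i+1$. Since
$z'y^{-1}\in B_iF_iB_i\subseteq E_i$, equation \eqref{cross} places the
position of that point in $E_i^*w'$, and distinct $y$ give distinct positions.
Finally, $w'\in(\{e\}\cup E_i)w_0$ by \eqref{move}, so $w'$ and $E_i^*w'$ lie
in $D_iw_0\subseteq Q_{i+1}(w_0)$. Thus \eqref{near} holds with $j=i$ and with
$b(P)$ in place of $\theta$.

We have $2^{-7n^4}\le\rho/n^8\le b(P)\le2$. It follows that
$W(a,\omega')\ge b(P)/2$ for at least $|P|/n$ points $\omega'\in\ell'$ with
height in $P$. So \eqref{mass} is at most $6n^9$ times the sum of
$W(a,\omega')$ over those points. The maximal tiles are disjoint. Summing over
them, and then over $\theta$ and $(\ell',a)$, we find by Lemma \ref{weights}
that the last group has mass
\[O(n^{13})\sum_{a,\omega'}W(a,\omega')=O(n^{19}2^{-n}N)=O(N/n^2).\qedhere\]
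\end{proof}

The approximations themselves are easier to handle, since along each line
they give rise to boundedly many martingales.

\begin{lemma}[Jumps of the Approximation]\label{approx}
Let $\varphi^k$ now be $u_n^k$ for the first function. Let $\psi^k$ be either
the second function itself for all $k$, or its remainder $r_n^k$ for all $k$.
For $0<\epsilon\le1$ there is a constant $c(n,\epsilon)$, depending only on
$n$ and $\epsilon$, such that
\[\sum_{\omega\text{ tame}}
J_{20\epsilon}\bigl(\tA_j(\varphi^j,\psi^j)(\omega):j\in I(\omega)\bigr)
\le c(n,\epsilon)N.\]
\end{lemma}

\begin{proof}
Define $\varphi_a$ as before. On each maximal witness for $(\ell',a)$, and for
$k$ up to its level, put
$X^{\ell',a}_k(z)=\ip{\varphi_a}{\psi^k_{\ell'}}_{P_k(z)}$. Resets occur only
where the second function is updated. So Lemmas \ref{resets}, \ref{runs}, and
\ref{few} give
\begin{equation}\label{alljumps}
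\sum_{\ell',a}\ \sum_{z\in Z_{\ell',a}}J_\epsilon(X_k^{\ell',a}(z))
=O(\epsilon^{-2}2^{4n^4}n^24^nN).
\end{equation}
For the empty type, put $X^{\ell',\emptyset}_k=0$.

Let $\omega$ have height $z_0$ and lie on $\ell$ and $\ell'$. Call $j$
\emph{bad} for $\omega$ if more than $\epsilon|F_j|$ heights $z\in F_jz_0$ have
one of the following properties:
\begin{itemize}
\item an update of level $j$ of the first function affects $(z,p_\ell(z))$;
\item $|X_j^{\ell',a}(z)-X_{j+1}^{\ell',a}(z)|\ge\epsilon$ for some $a$ for
which both are defined.
\end{itemize}
By double counting, the number of bad $(\omega,j)$ is at most $1/\epsilon$
times the sum of $5n^2N$ and \eqref{alljumps}.

Suppose that $\omega$ is tame, $j\in I(\omega)$ is not bad, and $a$ is the type
of $\omega$ at level $j+1$. Since $F_jz_0\subseteq P_{j+1}(z_0)$, each height
with neither property contributes to $\tA_j$ a term within $\epsilon$ of
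$X^{\ell',a}_{j+1}(z_0)$. Hence
\[|\tA_j(\varphi^j,\psi^j)(\omega)-X_{j+1}^{\ell',a}(z_0)|\le9\epsilon.\]

Now take a sequence of jumps $(j,j')$ of size $20\epsilon$ at $\omega$. Each
bad level is an endpoint of at most two of them. For at most $q(\omega)$ of
them, the types at levels $j+1$ and $j'+1$ differ. The others give jumps of
size $\epsilon$ in the sequences $X^{\ell',a}_k(z_0)$. We sum over $\omega$
and use \eqref{budget} and \eqref{alljumps}.
\end{proof}

\begin{theorem}\label{finite}
For $0<\epsilon\le1/2$ and $\gamma>0$ there is a $K$, depending only on
$\epsilon$ and $\gamma$, with the following property. If $F_0,\dots,F_L$ are
$\epsilon$-separated, then at most $\gamma N$ points $\omega$ satisfy
\[J_{50\epsilon}\bigl(A_j(f,h)(\omega):j\in I(\omega)\bigr)>K.\]
\end{theorem}

\begin{proof}
Write $e_{j,n}=\tA_j(r_n^j(f),r_n^j(h))$. By bilinearity,
\[e_{j,n}-e_{j,2n}=\tA_j\bigl(r_n^j(f)-r_{2n}^j(f),\,r_n^j(h)\bigr)
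+\tA_j\bigl(r_{2n}^j(f),\,r_n^j(h)-r_{2n}^j(h)\bigr).\]
Lemma \ref{error} applies to each term, with $f$ and $h$ in turn as the first
function. So outside $O(N/n)$ points we have
$|e_{j,n}-e_{j,2n}|\le24/n$ for all $j\in I(\omega)$. The tiles of $\cQ_j$ have
size at most $|C_j|$, so for large $n$ the set in \eqref{sparse} is empty.
Thus $e_{j,n}\to0$ as $n\to\infty$.

Summing over $n,2n,4n,\dots$, we find that outside $O(N/n)$ points,
$|e_{j,n}|\le48/n$ for all $j\in I(\omega)$. Fix $n\ge48/\epsilon$ so large
that these points, together with those which are not tame for $f$ or not tame
for $h$, number at most $\gamma N/2$. At any other point, \eqref{discrete}
shows that for $j\in I(\omega)$ the average $A_j(f,h)$ is within $3\epsilon$ of
\[\tA_j(u_n^j(f),h)+\tA_j(r_n^j(f),u_n^j(h)).\]
A jump of size $50\epsilon$ in $A_j(f,h)$ is then a jump of size $20\epsilon$
in one of these two terms. By Lemma \ref{approx} and Markov's inequality, any
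$K\ge4c(n,\epsilon)/\gamma$ will do.
\end{proof}

\section{Upcrossings}\label{upcross}

We now return to measure-preserving actions of an amenable group $G$.
Averaging over an orbit removes the restriction to deep levels.

\begin{lemma}\label{transfer}
Let $\epsilon,\gamma,K$ be as in Theorem \ref{finite}, and let $F_0,\dots,F_L$
be $\epsilon$-separated. For all commuting actions and all measurable
$f,h:X\to[-1,1]$,
\[\mu\{x:J_{50\epsilon}(A_{F_j}(f,h)(x))>5K\}\le8\gamma.\]
\end{lemma}

\begin{proof}
By amenability there is a finite $\Phi\subseteq G$ such that
$|C_j\Phi|\le\frac87|\Phi|$ for all $j$, and such that
$\Phi'=\Phi\cup\bigcup_jF_j\Phi$ satisfies $|\Phi'|^2\le2|\Phi|^2$. For each
$x$, apply Theorem \ref{finite} to the functions $f(T_zS_wx)$ and
$h(T_zS_wx)$ on $\Phi'\times\Phi'$, extended by zero. Their averages at
$(z,w)\in\Phi\times\Phi$ are $A_{F_j}(f,h)(T_zS_wx)$. Integrating and using
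invariance, we obtain
\begin{equation}\label{averaged}
\sum_{\omega\in\Phi\times\Phi}
\mu\bigl\{x:J_{50\epsilon}\bigl(A_{F_j}(f,h)(x):j\in I(\omega)\bigr)>K\bigr\}
\le2\gamma|\Phi|^2.
\end{equation}

The tiles of level $j+1$ meeting $\Phi$ lie in $C_{j+1}\Phi$. So by (S3), a
uniformly random $\omega\in\Phi\times\Phi$ fails to be $j$-deep with
probability at most $2/7$. Suppose $x$ has more than $5K$ jumps. Each has both
endpoints in $I(\omega)$ with probability at least $3/7$. Since
$\frac14+\frac34\cdot\frac15<\frac37$, with probability at least $1/4$ this
happens for at least a fifth of the jumps. Thus $x$ is counted in at least a
quarter of the terms of \eqref{averaged}.
\end{proof}

Call $(F_j)$ \emph{regular} if for each $\delta\in(0,1/2]$ there is a $d\ge1$
such that every finite subsequence whose indices are at least $d$, and at
least $d$ apart, is $\delta$-separated.

\begin{lemma}\label{regular}
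Every regular sequence is uniformly good.
\end{lemma}

\begin{proof}
Given $\epsilon\le1$ and $\gamma$, take $d$ for $\delta=\epsilon/50$. Among the
indices $j\ge d$, consider the $d$ residue classes modulo $d$ and the set of
multiples of $d+1$. Lemma \ref{transfer} is uniform in $L$. So there is a $K$,
independent of the system, such that outside a set of measure $\gamma$ each of
these $d+1$ subsequences of averages has $J_\epsilon\le K$.

Fix a point outside that set. In each subsequence, make a cut whenever the
value differs by at least $\epsilon$ from the value at the previous cut (or at
the start). Together the cuts divide the indices into at most $(d+1)K+1$
intervals, on each of which every subsequence varies by at most $2\epsilon$.
An interval of length at least $d(d+1)$ contains a multiple of $d+1$ in each
residue class, so on it the whole sequence varies by at most $6\epsilon$. A
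jump of size $7\epsilon$ must therefore start below $d$, cross a cut, or lie
in a shorter interval. This bounds $J_{7\epsilon}$ in terms of $d$ and $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sequence in (3) is regular by the example in Section \ref{notation}.

For (4) we use a theorem of Downarowicz, Huczek, and Zhang
\cite[Theorem 5.2]{dhz}. It provides nested partitions $\cR_i$ of $G$, each
consisting of right translates of finitely many finite sets, such that
$\sup_{R\in\cR_i}|gR\triangle R|/|R|\to0$ for every $g$. For
$j=0,1,\dots$, choose $\cP_j$, $B_j$, $\cQ_j$, $C_j$, and $F_j$, in that
order. Take the partitions far enough along $(\cR_i)$ that (S1) holds and (S3)
holds for all the sets $D_k$ already defined. Take $F_j$ far enough along the
given two-sided F{\o}lner sequence that (S2) holds with $\delta=1/(j+2)$. The
resulting subsequence is regular.

For (2), let $\Gamma_r$ be the ball of radius $r$ about $e$, and use the
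right-invariant word metric. We need two facts. First, $|\Gamma_r|/r^D$ has a
positive finite limit for some $D$ \cite{pan,bre}, so counting measure is
doubling. Second, Christ's theorem \cite[Theorem 11]{chr} then gives constants
$\kappa>1$ and $c,\eta>0$ and nested partitions $\cR_i$ with these properties.
Each $R\in\cR_i$ has diameter at most $\kappa^i/c$, contains a ball of radius
$c\kappa^i$, and for each $t>0$ has at most $t^\eta|R|/c$ points within
distance $t\kappa^i$ of its complement.

Let $M$ be large, and let $F_j=\Gamma_{r_j}$ with $r_0\ge M^3$ and
$r_{j+1}\ge M^3r_j$. Let $\cP_j$ be the last $\cR_i$ with
$\kappa^i\le r_j/M^2$, and let $\cQ_j$ be the last with $\kappa^i\le r_j/M$.
Put $B_j=\Gamma_{r_j/(cM^2)}$ and $C_j=\Gamma_{r_j/(cM)}$. For $Q\in\cQ_j$, the
set $B_j^2Q\setminus Q$ lies in the boundary layers, with $t=O(1/M)$, of nearby
tiles. These tiles have total size $O(|Q|)$ by doubling, where constants may
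now depend on the group. This gives (S1) for large $M$. The volume asymptotic
gives (S2) for any prescribed $\delta$. The boundary estimate gives (S3),
because $D_j$ has radius $O(r_j)$ and $r_{j+1}/M^2\ge Mr_j$.

Hence $(\Gamma_{\lceil\lambda^j\rceil})_j$ is regular for every $\lambda>1$. If
$F\subseteq F'$, then $|A_F-A_{F'}|\le2(1-|F|/|F'|)$. So for $\lambda$ close
to $1$ and all large $r$, the average over $\Gamma_r$ is within $\epsilon$ of
the average over the preceding ball $\Gamma_{\lceil\lambda^j\rceil}$. Thus
$J_{3\epsilon}$ for all balls is at most a constant plus $J_\epsilon$ for this
subsequence, which proves (2).

The same argument proves (1), with dyadic cubes as tiles and
$\{0,\dots,r-1\}^m$ as the averaging sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
For bounded functions and invertible transformations, apply Theorem
\ref{main}(1) to $T$ and $T^{-1}S$. In general, the values of $f$ and $h$ at
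$T^iS^jx$ form a stationary process indexed by $\mathbb N^2$, which extends to
one indexed by $\mathbb Z^2$. So the bound on jumps holds without
invertibility.

For unbounded functions, put $p'=p/(p-1)$. H\"older's inequality and
Birkhoff's theorem bound the upper limit of the absolute value of
\eqref{double} by
\[\mathbb E(|f|^p\mid\mathcal I_T)^{1/p}\,
\mathbb E(|h|^{p'}\mid\mathcal I_S)^{1/p'},\]
where $\mathcal I_T$ and $\mathcal I_S$ are the invariant $\sigma$-algebras.
Applying this to the errors made by truncating $f$ and $h$ gives the result.
\end{proof}

\subsection{Room for Improvement}

In a general amenable group we pass to a subsequence, as is already necessary
for a single action. For a single action, however, it suffices that the
sequence be \emph{tempered}, meaning
$|\bigcup_{i<j}F_i^{-1}F_j|=O(|F_j|)$ \cite{lin}. Our argument needs more room
than this in order to place tiles between the averaging sets.

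\begin{question}
Do the averages $A_{F_j}(f,h)$ of bounded functions converge almost everywhere
along every tempered two-sided F{\o}lner sequence?
\end{question}

We also do not treat three or more transformations. Lemma \ref{weights} tests
many lines against one function $\varphi_a$ of the height alone. With three
transformations, the natural approximations depend on further coordinates.

\section{Discussion for Computability Theorists}\label{discussion}

Almost everywhere convergence alone places the points with infinitely many
upcrossings of a rational interval in a null $\Pi^0_2$ set. That gives
convergence at weakly $2$-random points. To reach \ml\ randomness we need a
computable rate at which many upcrossings become unlikely, and the proof above
supplies one. For $G=\mathbb Z$ the tiles are dyadic intervals, and each of
$\lambda$, $d$, $n$, $c(n,\epsilon)$, and $K$ can be computed from rational
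$\epsilon$ and $\gamma$. Write $K(\epsilon,\gamma)$ for the resulting bound for
\eqref{double}.

As in \cite{ft}, a computable transformation need only be defined almost
everywhere. If it preserves measure, then all its iterates are defined at
every \ml\ random point.

\begin{proof}[Proof of Theorem \ref{random}]
We may assume $|f|,|h|\le1$. Fix rationals $\alpha<\beta$. Enumerate a cylinder
into $V_i$ when the computations of $T,S,f,h$ on it certify more than
$K(\beta-\alpha,2^{-i})$ passages of \eqref{double} from below $\alpha$ to
above $\beta$. The sets $V_i$ are uniformly effectively open, and $V_i$ has
measure at most $2^{-i}$. A \ml\ random point avoids some $V_i$, so its
averages cross $(\alpha,\beta)$ only finitely often. As this holds for every
rational interval, they converge.

Conversely, suppose $x$ is not \ml\ random. Franklin and Towsner
\cite[Theorem 4.2]{ft} give a computable measure-preserving $T$ and a
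computable set whose Birkhoff averages do not converge at $x$. Take $f$ to be
the indicator of this set, $h=1$, and $S=T$.
\end{proof}

\end{document}
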